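\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\side}{\mathrm{side}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\gen}[1]{\left\langle #1\right\rangle}
\newcommand{\g}{\gamma}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title{A combination theorem for surface subgroups\\ of lattices in $\SL(3,\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

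\begin{document}
\maketitle

\begin{abstract}
We prove that every lattice of unitary type in $\SL(3,\R)$ contains undistorted free products of closed surface groups, by bending reducible representations along a singular element.
\end{abstract}

\tableofcontents

\section{Introduction}

Klein's combination theorem \cite{Kle} builds a discrete free product out of two Kleinian groups that are far enough apart. In its virtual form, due to Baker and Cooper \cite{BC}, it only asks that two geometrically finite groups have disjoint limit sets. Dey, Kapovich and Leeb carried this over to semisimple Lie groups of higher rank; see also \cite{DK}.

\begin{thm}[\cite{DKL}]\label{thm:DKL}
Finitely many residually finite $P$-Anosov subgroups with pairwise antipodal limit sets have finite index subgroups which generate their free product, and this free product is again $P$-Anosov.
\end{thm}

The group $\SL(3,\R)$ is the subject of many of the open problems on discrete subgroups \cite{KDK}, and its lattices are known to contain interesting surface groups \cite{LRT}. Yet in $\SL(3,\R)$ Theorem \ref{thm:DKL} produces only virtually free groups, because of the following result of Canary and Tsouvalas.

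\begin{thm}[\cite{CT}]\label{thm:CT}
A torsion-free Anosov subgroup of $\SL(3,\R)$ is a free group or a closed surface group.
\end{thm}

Free products of discrete groups can be realized by raising the dimension \cite{DGK}. In dimension three one has to leave the Anosov class. Soifer did so for abelian factors, and found discrete copies of $\Z^2*\Z$ in $\SL(3,\R)$ in which $\Z^2$ is generated by singular elements; see \cite[Remark 1.5]{DH}, and \cite{DKT} for a nonarchimedean analogue.

\medskip
In this paper we show that closed surface groups can also be combined in $\SL(3,\R)$, and that this can be done inside lattices. The lattices in question are those of \emph{unitary type}, which come from Hermitian forms in three variables (see section \ref{sec:lattices}). They include all nonuniform lattices that are not commensurable with a conjugate of $\SL(3,\Z)$, and infinitely many commensurability classes of uniform lattices.

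\begin{thm}[Free products in lattices]\label{thm:main}
Let $\Delta<\SL(3,\R)$ be a lattice of unitary type. Then $\Delta$ contains an undistorted, Zariski dense subgroup of infinite index isomorphic to $\pi_1(S)*\Z^2$, where $S$ is a closed orientable hyperbolic surface. Consequently, $\Delta$ contains an undistorted copy of every finite free product of copies of $\pi_1(S)$, $\Z^2$ and $\Z$.
\end{thm}

In particular, these lattices have undistorted hyperbolic subgroups which are neither virtually free nor virtually surface groups. We know of no earlier example of such a subgroup in a lattice of $\SL(3,\R)$. If we do not ask for a lattice, the genera can be prescribed.

\begin{thm}\label{thm:real}
Every finite free product of infinite cyclic groups and fundamental groups of closed orientable surfaces is isomorphic to an undistorted discrete subgroup of $\SL(3,\R)$.
\end{thm}

Both theorems come from a more geometric result, Theorem \ref{thm:surface}. It provides closed surface groups $\Sigma<\SL(3,\R)$ together with a flag that is antipodal, in a uniform way, to all of its nontrivial $\Sigma$-translates. By the two theorems quoted above, no Anosov closed surface group has such a flag.

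The construction starts from a Fuchsian group in the upper left block, twisted by a character. Barbot \cite{Bar} showed that such a representation is Anosov when the character is small compared with the hyperbolic length. We use a character which reaches the limit of this range along exactly one simple closed geodesic. The corresponding element then has a repeated eigenvalue, so its centralizer contains a second copy of $\SL(2,\R)$. We bend, in the sense of Thurston and of Johnson and Millson \cite{JM}, by an element of that copy. Informally, bending tears the limit curve open, and a projective line passes through the gap. The proof is a sign argument for matrix coefficients. It allows large bending elements, which is what makes it work in a lattice.

\medskip
Our method needs singular semisimple elements. It therefore says nothing about $\SL(3,\Z)$ or about the lattices that come from division algebras of degree three, and it leaves open Kapovich's question whether $\SL(3,\Z)$ contains $\Z^2*\Z$ (see \cite{DH,KDK}). It also does not produce incoherent subgroups.

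Wang \cite[Theorem 1]{Wan} states that the right-angled Artin group of the pentagon embeds discretely in $\SL(3,\R)$. This would give discrete free products of surface groups, though not in lattices. However, the proof given there uses disjoint neighborhoods of the ideal boundaries of the parallel sets of two singular geodesics. In $\SL(3,\R)$ such boundaries always meet, since any two projective lines do. We do not use that statement, and Proposition \ref{prop:minimal} below shows that any Zariski dense copy of this Artin group acts minimally on the flag manifold.

\subsection*{Organization of this paper}
Section \ref{sec:background} collects what we need on lattices of unitary type and on bending. In section \ref{sec:estimates} we construct hyperbolic surfaces carrying a character that is dominated by a matrix entry. Section \ref{sec:flags} contains the main step, the construction of surface groups with free flags. In section \ref{sec:combination} we prove a combination theorem for groups with free flags and deduce Theorems \ref{thm:main} and \ref{thm:real}.

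\subsection*{Notations}
\begin{itemize}
\item $G=\SL(3,\R)$, and $e_1,e_2,e_3$ is the standard basis of $\R^3$
\item $G_{12}$, $G_{23}$ = the copies of $\SL(2,\R)$ acting on $\gen{e_1,e_2}$ and on $\gen{e_2,e_3}$
\item $|x|$ = Euclidean norm, $\|g\|$ = operator norm, $g_{ij}$ = matrix entries
\item $d$ = distance in the hyperbolic plane $\HH^2$
\item $C_0$ = the geodesic of $\HH^2$ with endpoints $[e_1],[e_2]\in\mathbb{P}(\R^2)$
\end{itemize}

\section{Geometric background}\label{sec:background}

\subsection{Flags and undistorted subgroups}

We represent a flag in $\R^3$ by a pair $(v,\varphi)$ of a nonzero vector and a nonzero covector with $\varphi(v)=0$. Two flags $(v,\varphi)$ and $(v',\varphi')$ are \emph{antipodal} if $\varphi(v')\neq0$ and $\varphi'(v)\neq0$. We write $v\otimes\varphi$ for the map $x\mapsto\varphi(x)v$.

A finitely generated subgroup $\Gamma<G$ is \emph{undistorted} if $\log\|\g\|\ge\kappa|\g|_\Gamma-\kappa'$ for some constants $\kappa,\kappa'>0$, where $|\cdot|_\Gamma$ is a word length. Equivalently, its orbit maps to the symmetric space are quasiisometric embeddings. Such a subgroup is discrete, and is undistorted in any lattice containing it. Since $\|g^{-1}\|\le\|g\|^2$ in $G$, it suffices to bound $\log(\|\g\|\|\g^{-1}\|)$ from below.

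\subsection{Lattices of unitary type}\label{sec:lattices}

We refer to \cite{Mor} for the standard facts in this subsection, and for the classification of lattices in $G$ mentioned in the introduction.

Let $F\subset\R$ be a totally real number field. Let $L\subset\R$ be a quadratic extension of $F$ which is complex over every other archimedean place of $F$, and let $x\mapsto\bar x$ be its Galois involution. Let $h=\diag(h_1,h_2,h_3)$, $h_i\in F^\times$, be definite at all those other places. Then
\[
\Delta_h=\{g\in\SL(3,\mathcal{O}_L)\mid \bar g^{\,t}hg=h\}
\]
is a lattice in $G$, and it is uniform if and only if $F\ne\Q$. A lattice is of \emph{unitary type} if it is commensurable with a conjugate of some $\Delta_h$. For example, one can take for $h$ the identity matrix, and $(F,L)=(\Q,\Q(\sqrt2))$ or $(\Q(\sqrt2),\Q(\sqrt[4]2))$.

We use three properties of $\Delta_h$.
\begin{enumerate}
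\item By Dirichlet's unit theorem there is a unit $u>1$ of $\mathcal{O}_L$ with $u\bar u=1$. Hence $\Delta_h$ contains
\begin{equation}\label{eq:A}
A_u=\{\diag(u^{n_1},u^{n_2},u^{n_3})\mid n_i\in\Z,\ n_1+n_2+n_3=0\}\cong\Z^2 .
\end{equation}
\item The group $\Delta_h\cap G_{12}$ is a lattice in $G_{12}$, uniform if $\diag(h_1,h_2)$ is anisotropic. This is automatic when $F\neq\Q$. When $F=\Q$, ternary Hermitian forms over $L$ are classified by their determinant modulo norms, so we can pass to an equivalent form for which $-h_1/h_2$ is not a norm. \emph{We always assume that $\Delta_h\cap G_{12}$ is uniform.}
\item By real approximation, the commensurator of $\Delta_h$ contains a dense subgroup of $G_{23}$.
\end{enumerate}

\begin{defn}[Admissible elements]
An element $b\in G_{23}$ is \emph{admissible} if
\begin{equation}\label{eq:b}
b=\begin{pmatrix}1&0&0\\0&p&q\\0&r&s\end{pmatrix},\qquad p>0,\quad s>0,\quad qr<0 .
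\end{equation}
\end{defn}

A rotation through an acute angle is admissible.

\begin{lem}\label{lem:b}
Some lattice $\Delta'$ commensurable with $\Delta_h$ contains an admissible element.
\end{lem}

\begin{proof}
The $G_{23}$-conjugacy class of $b_0=\diag(1,u,u^{-1})\in\Delta_h$ consists of all elements of $G_{23}$ with $p+s=u+u^{-1}$. It contains elements with $p,s>0$ and $ps<1$, and these are admissible because $qr=ps-1$. Admissibility is an open condition. So by property 3 there is $g\in G_{23}$ commensurating $\Delta_h$ such that $gb_0g^{-1}$ is admissible. Take $\Delta'=g\Delta_hg^{-1}$.
\end{proof}

\subsection{Geodesics and matrix entries}\label{sec:sides}

The \emph{positive} and \emph{negative sides} of $C_0$ are the half-planes bounded at infinity by the arcs $\{x_1x_2>0\}$ and $\{x_1x_2<0\}$. Diagonal elements of $\SL(2,\R)$ preserve each side.

Let $a\in\SL(2,\R)$ satisfy $d(C_0,aC_0)>0$, and let $\side(a)\in\{\pm1\}$ be the side of $C_0$ containing $aC_0$. The endpoints of $aC_0$ are the columns of $a$. So all entries of $a$ are nonzero, and
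\begin{equation}\label{eq:side}
\side(a)=\sgn(a_{11}a_{21})=\sgn(a_{12}a_{22}),\qquad
-\side(a^{-1})=\sgn(a_{11}a_{12})=\sgn(a_{21}a_{22}).
\end{equation}
The second formula is the first one applied to $a^{-1}$.

\begin{lem}\label{lem:orth}
Every finite index subgroup of $\Delta_h\cap G_{12}$ contains a hyperbolic element whose axis crosses $C_0$ orthogonally.
\end{lem}

\begin{proof}
Choose $a\in\Delta_h\cap G_{12}$ with $d(C_0,aC_0)>0$, and let $\sigma=\diag(1,-1,-1)\in\Delta_h$. The element $t=a\sigma a^{-1}\sigma$ lies in $\Delta_h\cap G_{12}$, and its $2\times2$ block has trace $2(a_{11}a_{22}+a_{12}a_{21})$. The two summands differ by $1$, and have the same sign by (\ref{eq:side}). So $t$ is hyperbolic. Now $\sigma$ acts on $\HH^2$ as the reflection in $C_0$, and $\sigma t\sigma=t^{-1}$. Hence the axis of $t$ is orthogonal to $C_0$. A power of $t$ lies in the given subgroup.
\end{proof}

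\subsection{Bending along a singular element}\label{sec:bending}

\begin{defn}[Marked surface groups]
A \emph{marked surface group} is a triple $(\Gamma,c,m)$, where $\Gamma<\SL(2,\R)$ is a torsion-free uniform lattice, $c=\diag(\lambda,\lambda^{-1})\in\Gamma$ with $|\lambda|>1$, and $m:\Gamma\to\Z$ is a homomorphism with $m(c)=1$. We require that $d(C_0,\g C_0)>0$ for all $\g\in\Gamma-\gen{c}$.
\end{defn}

Thus $c$ represents a simple closed geodesic, of length $\ell=2\log|\lambda|$. We call the translates $\g C_0$ \emph{walls}, and the components of the complement of their union \emph{regions}. Every wall inherits a positive and a negative side from $C_0$. Let $P_0$ be the region adjacent to $C_0$ on its negative side.

Let $u$ be the real cube root of $\lambda$, and put
\begin{equation}\label{eq:rho0}
\rho_0(\g)=\diag(\g,1)\cdot\diag(u,u,u^{-2})^{m(\g)}=u^{m(\g)}\diag(\g,\lambda^{-m(\g)}).
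\end{equation}
This is a representation $\Gamma\to G$, and $\rho_0(c)=u\,\diag(\lambda,\lambda^{-1},\lambda^{-1})$ commutes with $G_{23}$.

Fix $b\in G_{23}$. For a wall $C=\g C_0$ the element $b_C=\rho_0(\g)b\rho_0(\g)^{-1}$ is well defined. Given regions $P$ and $Q$, let $W_1,\dots,W_n$ be the walls crossed by a geodesic from $P$ to $Q$, in order, and put
\[
B(P,Q)=b_{W_1}^{\pm1}\cdots b_{W_n}^{\pm1}.
\]
The exponent is $+1$ for a crossing from the negative to the positive side, and $-1$ otherwise. The regions are the vertices of a tree whose edges are the walls. Hence $B(P,Q)B(Q,Q')=B(P,Q')$, and clearly $B(\g P,\g Q)=\rho_0(\g)B(P,Q)\rho_0(\g)^{-1}$. It follows that
\begin{equation}\label{eq:rho}
\rho_b(\g)=B(P_0,\g P_0)\,\rho_0(\g)
\end{equation}
is a representation $\Gamma\to G$. Its image lies in $\gen{\rho_0(\Gamma),b}$, and $\rho_b(c)=\rho_0(c)$.

\section{Estimates on hyperbolic surfaces}\label{sec:estimates}

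The functions $\lambda^{-m(\g)}$ and $\g_{22}$ agree on $\gen{c}$. In this section we find marked surface groups for which the first is much smaller than the second everywhere else.

\subsection{Domination of the character}

The \emph{weighted length} of a path in $\HH^2$ is its length, with the parts at distance more than $2$ from all walls counted with the factor $1/2$.

\begin{defn}[Isolated markings]\label{def:isolated}
Let $R\ge5$. A marked surface group $(\Gamma,c,m)$ is \emph{$R$-isolated} if
\begin{enumerate}
\item[(a)] $d(C_0,\g C_0)\ge R$ for all $\g\in\Gamma-\gen c$, and
\item[(b)] there is a point $o\in C_0$ such that, for every $\g\in\Gamma$, the segment $[o,\g o]$ has weighted length at least $|m(\g)|\,\ell$.
\end{enumerate}
\end{defn}

\begin{prop}[Domination]\label{prop:dom}
If $(\Gamma,c,m)$ is $R$-isolated, then for all $\g\in\Gamma-\gen c$,
\[
|\lambda|^{-m(\g)}\le 4e^{\ell+1-R/4}\,|\g_{22}| .
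\]
\end{prop}

\begin{proof}
Conjugating by a diagonal matrix does not change $\g_{22}$, so we may assume that $o$ is fixed by $\mathrm{SO}(2)$. Let $D=d(C_0,\g C_0)$. Following the common perpendicular of the two walls, we can write
\[
\g=\pm\begin{pmatrix}e^{x/2}&0\\0&e^{-x/2}\end{pmatrix}
\begin{pmatrix}\cosh\frac D2&\pm\sinh\frac D2\\ \pm\sinh\frac D2&\cosh\frac D2\end{pmatrix}
\begin{pmatrix}0&-1\\1&0\end{pmatrix}^{j}
\begin{pmatrix}e^{y/2}&0\\0&e^{-y/2}\end{pmatrix},\qquad j\in\{0,1\}.
\]
Multiplying $\g$ by $c$ on the left or on the right divides both sides of the desired inequality by $|\lambda|$. So we may assume that $|x|,|y|\le\ell/2$. Then
\[
|\g_{22}|\ge e^{-\ell/2}\sinh(D/2)\ge\tfrac14e^{(D-\ell)/2},\qquad d(o,\g o)\le D+\ell .
\]
The part of $[o,\g o]$ whose distance from $C_0$ lies strictly between $2$ and $R-2$ has length at least $R-4$. By (a), it is counted with the factor $1/2$. So (b) gives $|m(\g)|\ell\le D+\ell-(R-4)/2$, that is,
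\[
|\lambda|^{|m(\g)|}\le e^{(D+\ell)/2+1-R/4}.
\]
The two estimates together prove the proposition.
\end{proof}

\subsection{Existence of isolated markings}

We use twice the following fact. At distance $x$ from a geodesic, the derivative of the nearest point projection to that geodesic has norm $1/\cosh x$. This is less than $1/2$ when $x>2$.

\begin{lem}[Pinching]\label{lem:pinch}
For every $R\geq5$ there is an $R$-isolated marked surface group of genus two with $\ell\le1$.
\end{lem}

\begin{proof}
Fix a pants decomposition of the closed surface of genus two containing a nonseparating curve $c$. Let $S_\ell$ be the hyperbolic surface in which $c$ has length $\ell$, the other Fenchel--Nielsen coordinates being fixed. For small $\ell$ the collar $N_\ell$ of $c$ whose boundary curves have length $1$ is embedded, and its width tends to infinity as $\ell\to0$. The complements of these collars converge to a compact subsurface of a cusped surface, so they are uniformly bi-Lipschitz to each other; see \cite{Bus}.

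Identify $c$ with $\R/\Z$, and let $f:N_\ell\to\R/\Z$ be the nearest point projection. It is an isometry on each boundary curve. The complement of $N_\ell$ is connected, and the degrees of $f$ on its two boundary curves cancel. Hence $f$ extends over the complement, with a local Lipschitz constant $K$ independent of $\ell$.

Let $m=f_*$. Lift the holonomy of $S_\ell$ to $\SL(2,\R)$, and conjugate so that $c$ is diagonal. Condition (a) holds for small $\ell$. The lift of $\ell f$ to $\HH^2$ changes by $m(\g)\ell$ between $o$ and $\g o$. If $K\ell\le1/2$, its variation along any path is at most the weighted length of the path. This gives (b).
\end{proof}

In a lattice we cannot pinch. We pass to finite covers instead, using Scott's theorem \cite{Sco} that finitely generated subgroups of surface groups are intersections of finite index subgroups.

\begin{lem}[Finite covers]\label{lem:cover}
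Let $\Gamma_1<\SL(2,\R)$ be a torsion-free uniform lattice. Suppose that it contains $c=\diag(\lambda,\lambda^{-1})$, $|\lambda|>1$, and a hyperbolic element whose axis $D_0$ crosses $C_0$ orthogonally. Then for every $R\ge5$ there is an $R$-isolated marked surface group $(\Gamma,c,m)$ with $\Gamma$ of finite index in $\Gamma_1$.
\end{lem}

\begin{proof}
We may assume that $R\ge2\ell$. Let $o=C_0\cap D_0$, and let $t\in\Gamma_1$ translate along $D_0$ by a large distance $\ell'\ge2R$. Let $U^\pm$ be the two half-planes not containing $o$ that are bounded by the perpendiculars to $C_0$ at distance $\ell/2$ from $o$. Define $T^\pm$ in the same way, using $D_0$ and $\ell'/2$. Then $d(C_0,T^\pm)\ge R$, and for large $\ell'$ we also have $d(U^+\cup U^-,T^\pm)\ge2\ell$. So $H=\gen{c,t}$ is a Schottky group. Ping-pong with these four half-planes gives the following for $\g\in H$.
\begin{itemize}
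\item If $\g\notin\gen c$, then $\g C_0$ lies in some $c^nT^\pm$. Hence $d(C_0,\g C_0)\ge R$.
\item If $\g\notin\gen c\gen t$, then $\g D_0$ lies in some $c^nT^\pm$. Hence it misses $C_0$.
\item If $\g\notin\gen t\gen c\gen t$, then $\g D_0$ lies in some $t^kc^nT^\pm$ with $n\ne0$. Since $D_0\subset t^kc^n(U^+\cup U^-)$, we get $d(D_0,\g D_0)\ge2\ell$.
\end{itemize}

The group $H$ acts cocompactly on $Z=H(C_0\cup D_0)$. So the elements $\g\in\Gamma_1$ with $d(Z,\g Z)\le R$ form finitely many double cosets of $H$. By Scott's theorem there is a finite index subgroup $\Gamma<\Gamma_1$ which contains $H$ and misses all these double cosets other than $H$. The conclusions of the three statements above then hold for all $\g\in\Gamma$.

This gives (a). It also shows that $C_0$ and $D_0$ project to simple closed geodesics of $\Gamma\backslash\HH^2$ which cross exactly once. Let $m$ be the algebraic intersection number with the second geodesic, with the sign chosen so that $m(c)=1$.

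To prove (b), consider two distinct $\Gamma$-translates of $D_0$. Either they are at distance at least $2\ell$, or they are orthogonal to a common wall at points at least $\ell$ apart. In both cases every path between them has weighted length at least $\ell$; in the second case we see this by projecting to the wall.

If $\g\in\gen t$, then $m(\g)=0$. Otherwise, let $D_0,D_1,\dots,D_n=\g D_0$ be the translates of $D_0$ met by $[o,\g o]$, in order. The weighted length of this segment is at least $n\ell$. Move $o$ slightly off $D_0$, to a point $o'$. Then $m(\g)$ is the signed number of the $D_i$ which separate $o'$ from $\g o'$. If both $D_0$ and $D_n$ do so, they count with opposite signs. Thus $|m(\g)|\le n$, and (b) follows.
\end{proof}

\section{Free flags}\label{sec:flags}

\subsection{Definition and a criterion}

\begin{defn}[Free flags]
A flag $(v,\varphi)$ is \emph{free} for a subgroup $\Gamma<G$ if there is $\epsilon>0$ such that
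\[
|\varphi(\g v)|\ge\epsilon\|\g\|,\qquad\forall\g\in\Gamma-\{1\}.
\]
\end{defn}

Applying the inequality to $\g$ and $\g^{-1}$, we see that a free flag is antipodal to all its nontrivial translates. A group with a free flag is discrete, because $\varphi(v)=0$.

\begin{exmp}\label{ex:A}
For $u\ge6$, the flag $v=(1,1,1)^t$, $\varphi=(1,1,-2)$ is free for the group $A_u$ of (\ref{eq:A}). Indeed, in a nontrivial element the largest exponent occurs once or twice, and the corresponding coefficients of $\varphi$ have a nonzero integer sum. So $|\varphi(\g v)|\ge(1-3/u)\|\g\|$. Groups of this kind are the ones used by Soifer.
\end{exmp}

\begin{lem}\label{lem:open}
Let $V$ and $V^*$ be the closed balls of radius $\epsilon_0$ about a vector $v$ and a covector $\varphi$. If $g$ is a matrix with $\varphi'(gv')\ne0$ for all $v'\in V$ and $\varphi'\in V^*$, then $|\varphi(gv)|\ge\epsilon_0^2\|g\|/2$.
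\end{lem}

\begin{proof}
Fix $v'\in V$. Since $\varphi'\mapsto\varphi'(gv')$ has no zero in $V^*$, we have $\epsilon_0|gv'|\le|\varphi(gv')|$. Since $\varphi\circ g$ has no zero in $V$, we have $|\varphi(gv')|\le2|\varphi(gv)|$. Finally, $|gv'|\ge\epsilon_0\|g\|$ for some $v'\in V$.
\end{proof}

\subsection{Cone estimates}

For a sign $\sigma$ and $M>0$, put
\[
K_\sigma(M)=\{x\in\R^3\mid \sigma x_1x_2>0,\ |x_3|\le M|x_2|\}.
\]
We write $x^\sharp$ for the column $(|x_1|,|x_2|)^t$, and $a^\sharp$ for the matrix of absolute values of the entries of a $2\times2$ matrix $a$. Inequalities between these are meant entry by entry.

Fix an admissible element $b$ as in (\ref{eq:b}). Define
\begin{equation}\label{eq:flag}
v=\Big(1,\ 1,\ \frac{s+1}{q}\Big)^t,\qquad
\varphi=\Big(\varphi_1,\ -1,\ \frac{p+1}{r}\Big),\qquad
\varphi_1=1-\frac{(p+1)(s+1)}{qr}.
\end{equation}
Then $\varphi(v)=0$, and $\varphi_1>1$ because $qr<0$. Moreover,
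\begin{equation}\label{eq:flip}
b^{-1}v=(1,-1,*)^t,\qquad \varphi\circ b=(\varphi_1,1,*).
\end{equation}
These changes of sign will place the flag in the gap opened by the bending.

\begin{lem}[Crossing a wall]\label{lem:wall}
There are constants $\delta,\theta\in(0,1]$ and $M\ge1$, and closed balls $V$, $V^*$ of equal positive radius about $v$, $\varphi$, all depending only on $b$, with the following properties.
\begin{enumerate}
\item If $v'\in V$, then $v'\in K_+(M)$ and $b^{-1}v'\in K_-(M)$. The first two coordinates of both vectors have absolute value at least $1/2$.
\item If $y\in K_\sigma(\delta)$, then $b^{\pm1}y\in K_\sigma(M)$ and $(b^{\pm1}y)^\sharp\ge\theta y^\sharp$.
\item Let $\varphi'\in V^*$. Then $|\varphi'(y)|\ge(|y_1|+|y_2|)/4$ for $y\in K_-(\delta)$, and $|\varphi'(by)|\ge(|y_1|+|y_2|)/4$ for $y\in K_+(\delta)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose the balls so small that the first two coordinates of $v'$, $b^{-1}v'$, $\varphi'$ and $\varphi'\circ b$ are within $1/2$ of their values in (\ref{eq:flag}) and (\ref{eq:flip}). Then part 1 holds for large $M$.

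Choose $\delta$ so that the third coordinates of all $\varphi'$ and $\varphi'\circ b$ are at most $1/(4\delta)$ in absolute value. In each of the two cases of part 3, the terms involving $y_1$ and $y_2$ have the same sign. They contribute at least $(|y_1|+|y_2|)/2$, while the term involving $y_3$ is at most $|y_2|/4$. This proves part 3.

Finally, $(by)_2=py_2+qy_3$ and $(b^{-1}y)_2=sy_2-qy_3$. Let $\theta=\min(1,p/2,s/2)$, and decrease $\delta$ so that $\delta|q|\le\theta$. Then both numbers have the sign of $y_2$, and absolute value at least $\theta|y_2|$. Part 2 follows once $M\ge(|r|+p+s)/\theta$.
\end{proof}

\begin{lem}[Crossing a region]\label{lem:region}
Let $a\in\SL(2,\R)$ satisfy $d(C_0,aC_0)>0$, and let $A=\diag(a,\chi)$ with $|\chi|\le(\delta/M)|a_{22}|$. If $x\in K_{-\side(a^{-1})}(M)$, then
\[
Ax\in K_{\side(a)}(\delta)\qquad\text{and}\qquad(Ax)^\sharp=a^\sharp x^\sharp .
\]
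\end{lem}

\begin{proof}
Let $y=Ax$. By the second formula in (\ref{eq:side}), the two terms of $y_i=a_{i1}x_1+a_{i2}x_2$ have the same sign, for $i=1,2$. So $y^\sharp=a^\sharp x^\sharp$, and $\sgn(y_1y_2)=\sgn(a_{11}a_{21})=\side(a)$. Also $|y_3|\le|\chi|M|x_2|\le\delta|a_{22}x_2|\le\delta|y_2|$.
\end{proof}

\subsection{Surface groups with free flags}

\begin{thm}\label{thm:surface}
For every admissible $b$ there is $R_0=R_0(b)$ with the following property. Let $(\Gamma,c,m)$ be an $R$-isolated marked surface group with $R\ge R_0+4\ell$. Then the representation $\rho_b$ of (\ref{eq:rho}) is faithful, its image is undistorted, and the flag (\ref{eq:flag}) is free for its image.
\end{thm}

\begin{proof}
Let $\delta,\theta,M,V,V^*$ be as in Lemma \ref{lem:wall}. Choose $R_0\ge5$ with
\[
4e^{1-R_0/4}\le\delta/M\qquad\text{and}\qquad e^{-R_0/4}\le\theta .
\]
By Proposition \ref{prop:dom}, Lemma \ref{lem:region} applies to $\diag(a,\lambda^{-m(a)})$ for every $a\in\Gamma-\gen c$.

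Multiplying $g$ by a scalar changes neither $|\varphi(gv)|/\|g\|$ nor $\|g\|\|g^{-1}\|$. So we may work with $\rho(\g)=u^{-m(\g)}\rho_b(\g)$. For $n\neq0$,
\begin{equation}\label{eq:powers}
|\varphi(\rho(c^n)v)|=\varphi_1|\lambda^n-\lambda^{-n}|\ge(1-\lambda^{-2})\,\|\rho(c^n)\| .
\end{equation}

Now let $\g\in\Gamma-\gen c$. Let $C_1,\dots,C_{k-1}$ be the walls separating $C_0$ from $C_k=\g C_0$, in order. Write $C_i=g_iC_0$ with $g_0=1$ and $g_k=\g$, and put
\[
a_i=g_{i-1}^{-1}g_i\in\Gamma-\gen c,\qquad A_i=\diag(a_i,\lambda^{-m(a_i)}).
\]
For $0<i<k$ the wall $C_0$ separates $a_i^{-1}C_0$ from $a_{i+1}C_0$, so
\begin{equation}\label{eq:chain}
\side(a_{i+1})=-\side(a_i^{-1}).
\end{equation}

A geodesic from $P_0$ to $\g P_0$ crosses $C_1,\dots,C_{k-1}$. It crosses $C_0$ exactly when $\side(a_1)=+1$, and then from the negative to the positive side. It crosses $C_k$ exactly when $\side(a_k^{-1})=+1$, and then from the positive to the negative side. It crosses no other wall. Therefore (\ref{eq:rho0}) and (\ref{eq:rho}) give
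\begin{equation}\label{eq:product}
\rho(\g)=b^{\nu_0}A_1b^{\nu_1}A_2\cdots b^{\nu_{k-1}}A_kb^{\nu_k},
\end{equation}
where $\nu_i=\pm1$ for $0<i<k$, and
\[
\nu_0=\begin{cases}1&\text{if }\side(a_1)=+1,\\0&\text{if }\side(a_1)=-1,\end{cases}
\qquad
\nu_k=\begin{cases}-1&\text{if }\side(a_k^{-1})=+1,\\0&\text{if }\side(a_k^{-1})=-1.\end{cases}
\]

Let $v'\in V$ and $\varphi'\in V^*$. We apply the factors of (\ref{eq:product}) to $v'$ from right to left. By part 1 of Lemma \ref{lem:wall}, the vector $b^{\nu_k}v'$ lies in $K_{-\side(a_k^{-1})}(M)$. By Lemma \ref{lem:region}, the matrix $A_k$ sends it into $K_{\side(a_k)}(\delta)$. If $k>1$, then by part 2 of Lemma \ref{lem:wall} and (\ref{eq:chain}), the matrix $b^{\nu_{k-1}}$ sends the result into $K_{-\side(a_{k-1}^{-1})}(M)$, and we can continue. In the end, the vector $y=A_1b^{\nu_1}\cdots A_kb^{\nu_k}v'$ lies in $K_{\side(a_1)}(\delta)$, and
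\[
y^\sharp\ \ge\ \tfrac12\theta^{k-1}a_1^\sharp\cdots a_k^\sharp\,(1,1)^t\ \ge\ \tfrac12\theta^{k}\g^\sharp\,(1,1)^t .
\]
Part 3 of Lemma \ref{lem:wall} now gives
\begin{equation}\label{eq:key}
|\varphi'(\rho(\g)v')|\ \ge\ \tfrac18\theta^k\sum_{i,j}|\g_{ij}|\ \ge\ \tfrac18\theta^k\|\g\|\ >\ 0 .
\end{equation}

The balls $V$ and $V^*$ do not depend on $\g$. So Lemma \ref{lem:open} and (\ref{eq:powers}) give $\epsilon>0$ with $|\varphi(\rho(\g)v)|\ge\epsilon\|\rho(\g)\|$ for all $\g\ne1$. Hence $\rho_b$ is faithful and the flag is free.

It remains to bound the norms from below. The segment $[o,\g o]$ meets $C_0,\dots,C_k$, so $kR\le d(o,\g o)$ and $\theta^k\ge e^{-d(o,\g o)/4}$. The norm $\|\g\|$ is comparable to $e^{d(o,\g o)/2}$. By (\ref{eq:key}) there is $\kappa>0$ such that
\[
\|\rho(\g)\|\ge\kappa\,e^{d(o,\g o)/4},
\]
and this clearly holds on $\gen c$ as well. We apply it to $\g$ and to $\g^{-1}$. Since $\Gamma$ is cocompact, it follows that $\rho_b(\Gamma)$ is undistorted.
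\end{proof}

\section{A combination theorem}\label{sec:combination}

Groups with free flags can be combined without passing to finite index subgroups, and without any regularity assumption. The proof is a form of the ping-pong argument of Tits \cite{Tit}.

\begin{thm}[Combination theorem]\label{thm:comb}
Let $\Gamma_1,\Gamma_2<G$ be infinite subgroups which have free flags, and let $\Delta<G$ be any lattice. Then there is $g\in\Delta$ such that $\gen{\Gamma_1,g\Gamma_2g^{-1}}$ is discrete and naturally isomorphic to $\Gamma_1*\Gamma_2$. It is undistorted if $\Gamma_1$ and $\Gamma_2$ are.
\end{thm}

\begin{proof}
Let $(v_i,\varphi_i)$ be free for $\Gamma_i$, with $|v_i|=|\varphi_i|=1$ and a common constant $\epsilon\le1$. Choose $k_1,k_2\in\mathrm{SO}(3)$ with
\[
k_1e_1=v_1,\qquad e_3^*\circ k_1^{-1}=\varphi_1,\qquad k_2^{-1}e_3=v_2,\qquad e_1^*\circ k_2=\varphi_2 .
\]
Put $g_T=k_1\diag(T,1,T^{-1})k_2$. As $T\to\infty$, we have $g_T/T\to v_1\otimes\varphi_2$ and $g_T^{-1}/T\to v_2\otimes\varphi_1$. By the Howe--Moore theorem (see \cite{Mor}), the action of $G$ on $\Delta\backslash G$ is mixing. So for every neighborhood $O$ of the identity, $Og_TO$ meets $\Delta$ once $T$ is large. Hence there are $T\ge4/\epsilon$ and $g\in\Delta$ with
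\[
\|T^{-1}g-v_1\otimes\varphi_2\|\le\epsilon^2/16,\qquad \|T^{-1}g^{-1}-v_2\otimes\varphi_1\|\le\epsilon^2/16 .
\]

Let $U_i$ be the set of nonzero vectors $x$ such that $x/|x|$ is within $\epsilon/4$ of $\pm v_i$. Put $\hat\g=g^{-1}\g$ for $\g\in\Gamma_1-\{1\}$, and $\hat\g=g\g$ for $\g\in\Gamma_2-\{1\}$. If $\g\in\Gamma_i-\{1\}$ and $x\in U_i$, then $|\varphi_i(\g x)|\ge\frac34\epsilon\|\g\||x|$. So $T^{-1}\hat\g x$ equals $\varphi_i(\g x)v_{3-i}$ up to a relative error of at most $\epsilon/12$. It follows that
\begin{equation}\label{eq:pp}
\hat\g x\in U_{3-i},\qquad|\hat\g x|\ge\tfrac12\epsilon T\|\g\||x|\ge2\|\g\||x| .
\end{equation}

Let $\pi:\Gamma_1*\Gamma_2\to G$ be the inclusion on $\Gamma_1$ and conjugation by $g$ on $\Gamma_2$. For a reduced word $w=\g_1\cdots\g_n$, we have $\hat\g_1\cdots\hat\g_n=g^{-j}\pi(w)g^{j'}$ with $j,j'\in\{0,1\}$. By (\ref{eq:pp}),
\[
\|\pi(w)\|\ \ge\ \frac{2^n\,\|\g_1\|\cdots\|\g_n\|}{\|g\|\|g^{-1}\|}.
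\]
The groups $\Gamma_i$ are discrete, so only finitely many $w$ have $\|\pi(w)\|$ below a given bound. Thus $\pi$ has discrete image and finite kernel. A finite normal subgroup of a nontrivial free product is trivial. The last assertion follows from the same inequality by taking logarithms.
\end{proof}

\begin{rem}
Let $\Sigma$ be a closed orientable hyperbolic surface group, and choose nontrivial $x\in\Z^2$ and $y\in\Sigma$. In $\Sigma*\Z^2$, the conjugates $x^i\Sigma x^{-i}$ and $y^j\Z^2y^{-j}$, for $1\le i,j\le n$, generate their free product, and this subgroup is undistorted. Indeed, in a reduced word in these conjugates no letter of $\Sigma$ or $\Z^2$ is cancelled or merged, apart from the conjugating powers. Passing to subgroups of the factors, we see that $\Sigma*\Z^2$ contains an undistorted copy of every finite free product whose factors are $\Z$, $\Z^2$, or finite index subgroups of $\Sigma$.
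\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:real}]
Fix any admissible $b$. By Lemma \ref{lem:pinch} with $R=R_0(b)+4$, and Theorem \ref{thm:surface}, there is an undistorted surface group $\Sigma<G$ of genus two with a free flag. By Example \ref{ex:A} and Theorem \ref{thm:comb}, the group $G$ contains an undistorted copy of $\Sigma*\Z^2$. Every closed orientable surface of genus at least two covers the surface of genus two, so the remark completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\Delta$ is commensurable with $\Delta_h$. By Lemma \ref{lem:b} there is a commensurable lattice $\Delta'$ containing an admissible element $b$. Let $\Gamma_1$ be a torsion-free finite index subgroup of $\Delta'\cap\Delta_h\cap G_{12}$. Replace the unit $u$ by a power so that
\[
u\ge6,\qquad A_u<\Delta\cap\Delta',\qquad c=\diag(u^3,u^{-3},1)\in\Gamma_1 .
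\]
Now $b$ and $\ell=6\log u$ are fixed. By Lemmas \ref{lem:orth} and \ref{lem:cover}, there is an $(R_0(b)+4\ell)$-isolated marked surface group $(\Gamma,c,m)$ with $\Gamma<\Gamma_1$. By (\ref{eq:rho0}) we have $\rho_0(\Gamma)<\Delta'$, and hence $\rho_b(\Gamma)<\Delta'$.

By Theorem \ref{thm:surface}, the group $\rho_b(\Gamma)$ is an undistorted closed surface group with a free flag. So is its finite index subgroup $\Sigma=\rho_b(\Gamma)\cap\Delta$. By Example \ref{ex:A} and Theorem \ref{thm:comb}, there is $g\in\Delta$ such that
\[
\Pi=\gen{A_u,\,g\Sigma g^{-1}}<\Delta
\]
is undistorted and isomorphic to $\Z^2*\Sigma$. It maps onto $\Z$, so it has infinite index, by property (T). The remark above gives the other free products.

Suppose that $\Pi$ is not Zariski dense. Then some finite index subgroup $\Pi'$ preserves a nondegenerate quadratic form, a point of $\mathbb{P}(\R^3)$, or a line. The first is impossible, because $\Pi'$ contains a nontrivial power of $\diag(u,u,u^{-2})$. If $\Pi'$ fixes a point, this is a coordinate point, and $\Pi'$ acts on the pencil of lines through it with solvable kernel. This kernel meets $A_u$ nontrivially. But a finite index subgroup of $\Z^2*\Sigma$ has no nontrivial solvable normal subgroup. The case of a line is dual.
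\end{proof}

\medskip
We end with a limit on how far such constructions can go. The free products above contain $\Z^2$, and one would like to obtain further right-angled Artin groups by a ping-pong argument in the flag manifold. Any right-angled Artin group which is not a free product of abelian groups contains $F_2\times\Z$, and this leaves no room for such an argument. For related criteria in $\SL(3,\Z)$, see \cite[Theorem 1.4]{DH}.

\begin{prop}\label{prop:minimal}
A Zariski dense discrete subgroup $\Gamma<G$ which contains $F_2\times\Z$ acts minimally on the flag manifold.
\end{prop}

\begin{proof}
Let $\Lambda$ be the unique minimal closed invariant set of flags \cite{Ben97}; it is Zariski dense. A generator $z$ of the factor $\Z$ has nonsolvable centralizer. So, after conjugating and passing to a power, $z=\diag(\mu,\mu,\mu^{-2})$ with $\mu>1$. Then $E=[F_2,F_2]$ is a nonelementary discrete subgroup of $G_{12}$.

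For hyperbolic $w\in E$, let $\lambda_w$ be its eigenvalue of largest modulus and $\pi_w$ the corresponding spectral projection of $\R^2$. The numbers $|\lambda_w|$ generate a dense subgroup of $\R_{>0}$ by \cite{Ben00}. If $w,w'$ have disjoint axes with no common endpoint, then $\mathrm{tr}(\pi_w\pi_{w'})$ and $\mathrm{tr}(\pi_w\pi_{w'^{-1}})$ have opposite signs, by (\ref{eq:side}). So one of $w^{2n}w'^{\pm2n}$ is hyperbolic with negative eigenvalues for large $n$. Hence the $\lambda_w$ generate a dense subgroup of $\R^\times$.

Let $M_w$ be the closed subgroup of $\R^\times$ generated by $\lambda_w$ and $\mu^3$. The group $\R^\times/\gen{\mu^3}$ is compact. So for each $t\in M_w$, the rank two map $\diag(t\pi_w,1)$ is a projective limit of elements $z^kw^n$. It therefore sends into $\Lambda$ every flag of $\Lambda$ whose line does not pass through its kernel.

Fix a hyperbolic $w_0\in E$ with attracting eigenvector $\xi$. Let $N$ be the projective line through $[\xi]$ and $[e_3]$, and let
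\[
X=\{t\in\R^\times\mid([t\xi+e_3],N)\in\Lambda\}.
\]
This set is closed in $\R^\times$ and invariant under $\gen{\mu^3}$. It is nonempty, as we see by applying $\diag(\pi_{w_0},1)$ to a generic flag of $\Lambda$. The numbers $t$ with $tX\subset X$ form a closed semigroup containing $\gen{\mu^3}$, and hence a group.

Every hyperbolic element of $E$ has a conjugate $w$ in $E$ with $\pi_{w_0}\pi_w\xi=\kappa\xi$, $\kappa\ne0$. Applying $\diag(t\pi_w,1)$ and then $\diag(\pi_{w_0},1)$, we get $\kappa M_wX\subset X$. So the group just mentioned contains every $\lambda_w$, and $X=\R^\times$.

Thus $\Lambda$ contains all flags with line $N$. By minimality, whenever $\Lambda$ contains a flag, it contains all flags with the same line. The same argument for the dual representation shows that it contains all flags with the same point. Any two flags are joined by a chain of such moves, so $\Lambda$ is the whole flag manifold.
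\end{proof}

We expect that Klein combination in $\SL(3,\R)$ cannot produce incoherent groups at all. We have not been able to prove this.

\begin{conj}
Every finitely generated subgroup of $\SL(3,\R)$ which has a free flag is finitely presented.
\end{conj}

\end{document}
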